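\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Bel}{\mathbf B}
\newcommand{\Dis}{\mathbf D}
\newcommand{\Mat}{\mathbf M}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RT}{\mathcal R}
\newcommand{\Pol}{\mathcal P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\begin{document}

\title[The Riesz--Titchmarsh transform]{The norm of the Riesz--Titchmarsh transform\\ via Bellman function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Riesz--Titchmarsh transform on $\ell^p$ has the same norm as
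the Hilbert transform on $L^p$ for every $1<p<\infty$. This follows from the
coincidence of three Bellman functions. The same coincidence gives the norms of
all fractional shifts on $\ell^p$ and the sharp constants in the inequalities of
Plancherel--P\'olya, Marcinkiewicz--Zygmund and Matsaev.
\end{abstract}

\maketitle

\section{Introduction}

Burkholder~\cite{Bu} computed the $L^p$ norm of the martingale transform with
the help of one special function. Vasyunin and Volberg~\cite{VV} derived this
function from an extremal problem and asked how far the technique reaches. Their
scheme has three steps. One defines the Bellman function of the problem, finds a
candidate for it in a suitable class of concave functions, and verifies the
candidate by integrating it against the joint distribution of a function and its
transform. Burkholder's function has recently been verified for the
Beurling--Ahlfors transform as well~\cite{Ag}. For the Hilbert transform
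$$
Hf(x)=\frac1\pi\,\mathrm{p.v.}\!\int_\R\frac{f(y)}{x-y}\,dy
$$
the relevant class consists of subharmonic functions, and the outcome is the
theorem of Pichorides~\cite{Pi} and Cole (see~\cite{Ga}):
$$
\|H\|_{L^p\to L^p}=\cot\frac\pi{2p^*}\,,\qquad
p^*=\max\Big(p,\frac p{p-1}\Big),\quad 1<p<\infty\,.
$$

One of the oldest problems of this kind has resisted the method. Riesz~\cite{Ri}
and Titchmarsh~\cite{Ti} proved the boundedness on $\ell^p(\Z)$ of the operator
$$
(\RT a)_n=\frac1\pi\sum_{m\in\Z}\frac{a_m}{n-m+\frac12}\,.
$$
Its norm is at least that of $H$. Titchmarsh asserted in 1926 that the two norms
are equal, and withdrew the proof a year later. Equality was known for $p=2^k$
(see~\cite{La}). Ba\~nuelos and Kwa\'snicki~\cite{BK2} proved it when $p^*$ is an
even integer, and this is the state of the problem reported in~\cite{DIPV}.
Earlier they had found, for all $p$, the norm of the convolution with
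$1/(\pi n)$~\cite{BK1}. That operator is an average of translates of $\RT$, so
its estimate is the weaker one. Laeng~\cite{La} conjectured, more generally, that
the fractional shift
$$
(T_ta)_n=\frac{\sin\pi t}\pi\sum_{m\in\Z}\frac{a_m}{n-m+t}\,,\qquad 0<t<1\,,
$$
has the same norm as $\cos\pi t\cdot I+\sin\pi t\cdot H$. Note that
$\RT=T_{1/2}$.

We prove both conjectures. In fact, every linear inequality between the numbers
$\|T_ta\|_p^p$ turns out to be equivalent to its continuous counterpart. In
particular, we find the best constants in the Plancherel--P\'olya
inequalities~\cite{PP}, which compare $\int|F|^p$ with $\sum|F(n)|^p$ for entire
functions of type $\pi$, and in the Marcinkiewicz--Zygmund inequalities.
Lubinsky~\cite{Lu} showed that these two problems have the same constants. We also
get the best constant in Matsaev's inequality between the real and imaginary
parts of a triangular matrix. For $p=2^k$ it goes back to Gohberg and
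Krein~\cite{GK}.

The difficulty lies in the verification. The sequence $a$ lives on the integers
and $\RT a$ lives on the half-integers, so they have no natural joint
distribution. We manufacture one. In the periodic setting the entries of $T_ta$
are the eigenvalues of $\re(e^{-i\pi t}V)$ for a single triangular Toeplitz
matrix $V$. This is a simple case of Clark's unitary perturbations~\cite{Cl}, and
the link between Volterra operators and discrete Hilbert transforms is already
present in~\cite{GK}. A theorem of Hein\"avaara~\cite{He}, which is our main tool,
attaches a positive measure on the plane to any two Hermitian matrices. The key
step of this paper is to show that for the pair $\re V$, $\im V$ this measure
satisfies Jensen's inequality for subharmonic functions, relative to the spectrum
of $V$. It can then play the part of the Jensen measure in Cole's argument.

\section{Notations and definitions}

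For a complex number $w$, a square matrix $V$ and a real $t$ we write
$$
[w]_t=\re(e^{-i\pi t}w)\,,\qquad
[V]_t=\tfrac12\big(e^{-i\pi t}V+e^{i\pi t}V^*\big)\,.
$$
Thus $[V]_0=\re V$ and $[V]_{1/2}=\im V$. The operator norm is $\|V\|$, and
$\|V\|_p^p=\tr|V|^p$. The symbol $\av\cdot$ stands for the average over the unit
circle. We allow all exponents $0<p<\infty$ and put $p^*=\infty$ if $p\le1$. We
shall use the identities
\begin{equation}
\label{averages}
\int_0^1|[w]_t|^p\,dt=c_p|w|^p\,,\qquad\int_0^1\log|2[w]_t|\,dt=\log|w|\,,
\end{equation}
where $c_p=\int_0^1|\cos\pi t|^p\,dt$.

Let $H^p$ be the Hardy space of the upper half-plane. Let $PW^p$ be the space of
entire functions of exponential type at most $\pi$ that belong to $L^p(\R)$. Such
functions are bounded on $\R$, their spectrum lies in $[-\pi,\pi]$, and
by~\cite{PP}
\begin{equation}
\label{rough}
\sum_{n\in\Z}|F(n+t)|^p\le C(p)\int_\R|F|^p\,,\qquad t\in\R\,.
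\end{equation}
For $1<p<\infty$ the formula
$F(x)=\frac{\sin\pi x}\pi\sum_m\frac{a_m}{x-m}$ defines a bijection between
$\ell^p$ and $PW^p$, also by~\cite{PP}. Under this bijection
\begin{equation}
\label{samples}
F(n)=(-1)^na_n\,,\qquad F(n+t)=(-1)^n(T_ta)_n\,.
\end{equation}

We need a periodic version of $PW^p$. For $N\ge1$ and $\lambda\in\C$, let
$\Pol_N(\lambda)$ be the set of functions
\begin{equation}
\label{periodic}
F(x)=\tfrac12e^{-i\pi x}P(e^{2\pi ix/N})\,,\qquad P(z)=\sum_{k=0}^N\alpha_kz^k\,,
\end{equation}
with $\alpha_{N-k}=\overline{\alpha_k}$ and $\alpha_0=\lambda$. They are real on
$\R$, and $|F|$ has period $N$. For even $N$ the set $\Pol_N(0)$ consists of all
real $N$-periodic trigonometric polynomials with frequencies in $(-\pi,\pi)$.

\medskip

\noindent{\bf Definition.} Fix $p$ and a finite signed measure $\kappa$ on
$[0,1]$, and put
$$
\Psi(w)=\int|[w]_t|^p\,d\kappa(t)\,,\qquad w\in\C\,.
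$$
The continuous, discrete and matrix Bellman functions are
\begin{align*}
\Bel(\lambda)&=\inf_G\ \av{\Psi(G)}\,,\\
\Dis(\lambda)&=\inf_{N,\,F}\ \frac1N\int\sum_{n=0}^{N-1}|F(n+t)|^p\,d\kappa(t)\,,\\
\Mat(\lambda)&=\inf_{N,\,V}\ \frac1N\int\tr|[V]_t|^p\,d\kappa(t)\,.
\end{align*}
Here $G$ runs over analytic polynomials with $G(0)=\lambda$, the function $F$ runs
over $\Pol_N(\lambda)$, and $V$ runs over the $N\times N$ matrices whose only
eigenvalue is~$\lambda$.

\medskip

\noindent{\bf Remark 1.} All three functions are $p$-homogeneous; for example,
$\Bel(\tau\lambda)=\tau^p\Bel(\lambda)$ for $\tau>0$. Their value at the origin is
therefore $0$ or $-\infty$.

\medskip

\noindent{\bf Remark 2.} The basic example is $\kappa=C^p\delta_0-\delta_{1/2}$,
for which $\Psi(x+iy)=C^p|x|^p-|y|^p$. Then $\Bel(0)=0$ is the conjugate function
inequality with constant $C$, and $\Dis(0)=0$ is a periodic form of
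$\|\RT\|\le C$. The equality $\Mat(0)=0$ says that $\|\im V\|_p\le C\|\re V\|_p$
for all nilpotent $V$.

\medskip

\noindent{\bf Remark 3.} If $p=2$ and $C=1$ in this example, then
$\Psi(w)=\re w^2$ and $\int\tr|[V]_t|^2\,d\kappa=\re\tr V^2$. Hence
$\Bel(\lambda)=\Mat(\lambda)=\re\lambda^2$.

\section{The main result}

We count the constant $-\infty$ as a subharmonic function.

\begin{theorem}
\label{main}
For every $0<p<\infty$ and every $\kappa$ we have $\Bel=\Dis=\Mat$, and this
function is the greatest subharmonic minorant of $\Psi$. Moreover, every
$N\times N$ matrix $V$, with eigenvalues $\lambda_1,\dots,\lambda_N$ counted with
algebraic multiplicity, satisfies
\begin{equation}
\label{trace}
\int\tr|[V]_t|^p\,d\kappa(t)\ge\sum_{j=1}^N\Bel(\lambda_j)\,.
\end{equation}
\end{theorem}

\begin{theorem}
\label{norm}
For $1<p<\infty$ and $0<t<1$,
$$
\|T_t\|_{\ell^p\to\ell^p}=\|\cos\pi t\cdot I+\sin\pi t\cdot H\|_{L^p\to L^p}\,.
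$$
In particular, $\|\RT\|_{\ell^p\to\ell^p}=\cot\dfrac\pi{2p^*}$.
\end{theorem}

\noindent{\bf Remark.} The norm on the right was computed by Hollenbeck, Kalton
and Verbitsky~\cite{HKV}. With their formula, Theorem~\ref{norm} reads
$$
\|T_t\|_{\ell^p\to\ell^p}^p=\max_{\vf\in\R}\,
\frac{|\cos(\vf+\pi t)|^p+|\cos(\vf+\pi t+\frac\pi p)|^p}
{|\cos\vf|^p+|\cos(\vf+\frac\pi p)|^p}\,.
$$

\section{How to compare the Bellman functions}

The continuous function is described by a theorem of Poletsky~\cite{Po} and
Bu--Schachermayer~\cite{BS}, which we need only in one variable.

\begin{thmA}
Let $\Psi\colon\C\to\R$ be continuous. The infimum of $\av{\Psi(G)}$ over analytic
polynomials with $G(0)=\lambda$, as a function of $\lambda$, is the greatest
subharmonic minorant of $\Psi$.
\end{thmA}

So $\Bel$ is our candidate for $\Dis$ and $\Mat$. In this section we prove
$\Mat\le\Dis\le\Bel$ by passing test objects from one problem to the next.

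\begin{lemma}
\label{DB}
$\Dis\le\Bel$.
\end{lemma}

\begin{proof}
Let $G$ be a polynomial with $G(0)=\lambda$, and let $N>\deg G$. The function
$F(x)=\re\big(e^{-i\pi x}G(e^{2\pi ix/N})\big)$ has the form~\eqref{periodic} with
$P(z)=G(z)+z^N\overline{G(1/\bar z)}$. So it belongs to $\Pol_N(\lambda)$. As
$N\to\infty$,
$$
\frac1N\sum_{n=0}^{N-1}|F(n+t)|^p
=\frac1N\sum_{n=0}^{N-1}\big|[G(e^{2\pi i(n+t)/N})]_t\big|^p
\longrightarrow\av{\,|[G]_t|^p}
$$
uniformly in $t$. Integration against $\kappa$ gives
$\Dis(\lambda)\le\av{\Psi(G)}$.
\end{proof}

\begin{lemma}
\label{MD}
For every $F\in\Pol_N(\lambda)$ there is an $N\times N$ matrix $V$ with the only
eigenvalue $\lambda$ such that, for every real $t$, the eigenvalues of $[V]_t$ are
$$
(-1)^nF(n+t)\,,\qquad n=0,\dots,N-1\,.
$$
Consequently, $\Mat\le\Dis$.
\end{lemma}

\begin{proof}
Let $S$ be the nilpotent shift on $\C^N$, that is, $Se_j=e_{j+1}$ for $j<N$ and
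$Se_N=0$. With $P$ from~\eqref{periodic}, put $V=P(S)$. This matrix is triangular,
and all its diagonal entries equal $\lambda$.

Fix $t$ and consider $Y=S+e^{2\pi it}(S^*)^{N-1}$. It is the cyclic shift that
sends $e_N$ to $e^{2\pi it}e_1$. Its characteristic polynomial is
$z^N-e^{2\pi it}$, so its eigenvalues are $z_n=e^{2\pi i(n+t)/N}$. Its powers are
$$
Y^k=S^k+e^{2\pi it}(S^*)^{N-k}\,,\qquad 0\le k\le N\,.
$$
Since $\alpha_{N-k}=\overline{\alpha_k}$, we obtain $P(Y)=V+e^{2\pi it}V^*$. Thus
$[V]_t=\frac12e^{-i\pi t}P(Y)$, and the eigenvalues of this matrix are
$\frac12e^{-i\pi t}P(z_n)=(-1)^nF(n+t)$.
\end{proof}

\section{Proof of Theorem~\ref{main}. Verification}

It remains to prove~\eqref{trace}, which contains the inequality $\Mat\ge\Bel$.
Fix an $N\times N$ matrix $V$ with eigenvalues $\lambda_j$, and put
$$
dm(s)=\frac{1-s}s\,ds\,,\qquad 0<s<1\,.
$$
Here is the main theorem of Hein\"avaara~\cite{He}, applied to the Hermitian
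matrices $\re V$ and $\im V$.

\begin{thmB}
There is a positive Borel measure $\mu$ on $\C\setminus\{0\}$ such that
\begin{equation}
\label{marginals}
\int f([w]_t)\,d\mu(w)=\int_0^1\tr f(s[V]_t)\,dm(s)
\end{equation}
for every real $t$ and every Borel function $f\colon\R\to[0,\infty]$ with
$f(0)=0$.
\end{thmB}

In~\cite{He} the identity is stated for functions such that $f(x)/x$ is locally
integrable. The form above follows by monotone convergence. It also holds for a
signed $f$ whenever the two sides are finite for $|f|$.

Take for $f$ the indicator of $\{|x|>\|V\|\}$ and let $t$ run over the rationals.
This shows that $\mu$ is concentrated in the disc $|w|\le\|V\|$. The total mass of
$\mu$ is infinite unless $V=0$, but the choice $f(x)=|x|$ with $t=0$ and
$t=\frac12$ gives $\int|w|\,d\mu<\infty$.

We shall compare $\mu$ with the measure $\mu_0$ defined by
$$
\int g\,d\mu_0=\sum_{j\colon\lambda_j\ne0}\,\int_0^1g(s\lambda_j)\,dm(s)\,.
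$$
It is concentrated in the same disc, and $\int|w|\,d\mu_0<\infty$. The comparison
rests on an elementary inequality for determinants.

\begin{lemma}
\label{det}
For every square matrix $W$,
$$
\int_0^1\log|\det(2[W]_t)|\,dt\ge\log|\det W|\,.
$$
Equality holds if $(Wx,x)\ne0$ for all $x\ne0$.
\end{lemma}

\begin{proof}
Consider the polynomial $q(z)=\det(W+zW^*)$. We have
$|\det(2[W]_t)|=|q(e^{2\pi it})|$ and $q(0)=\det W$. So the inequality is Jensen's,
and it is an equality if $q$ has no zeros in the open unit disc. If $q(z)=0$, there
is $x\ne0$ with $(W+zW^*)x=0$, and then $(Wx,x)=-z\,\overline{(Wx,x)}$. Under the
last assumption of the lemma this forces $|z|=1$.
\end{proof}

\begin{lemma}
\label{potential}
For every $\zeta\ne0$,
\begin{equation}
\label{pot}
\int\log\Big|1-\frac w\zeta\Big|\,d\mu(w)\ge
\int\log\Big|1-\frac w\zeta\Big|\,d\mu_0(w)\,,
\end{equation}
with equality if $|\zeta|>\|V\|$. For every $0<\ve<1$ we also have
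\begin{equation}
\label{abs}
\int\Big|\log\Big|1-\frac w\zeta\Big|\Big|\,d(\mu+\mu_0)(w)
\le C(V,\ve)\,|\zeta|^{-\ve}\,.
\end{equation}
\end{lemma}

\begin{proof}
For any complex $z$ the number $|1-sz|$ lies between $|1-s|z||$ and $1+s|z|$.
Hence
\begin{equation}
\label{elem}
\int_0^1\big|\log|1-sz|\big|\,dm(s)\le
\int_0^{|z|}\Big(\big|\log|1-y|\big|+\log(1+y)\Big)\frac{dy}y\le C_\ve|z|^\ve\,.
\end{equation}
This proves~\eqref{abs} for $\mu_0$.

For those $t$ for which $[\zeta]_t\ne0$, put $f_t(x)=\log|1-x/[\zeta]_t|$.
By~\eqref{marginals} and~\eqref{elem},
$$
\int|f_t([w]_t)|\,d\mu(w)=\int_0^1\tr|f_t|(s[V]_t)\,dm(s)
\le C_\ve N\|V\|^\ve\,|[\zeta]_t|^{-\ve}\,.
$$
The integral of the right side over $0\le t\le1$ is a finite constant times
$|\zeta|^{-\ve}$. By~\eqref{averages},
$$
\log\Big|1-\frac w\zeta\Big|=\int_0^1f_t([w]_t)\,dt\,.
$$
So~\eqref{abs} holds for $\mu$ as well. The same bound allows us to apply Fubini's
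theorem on both sides of~\eqref{marginals}, and we get
$$
\int\log\Big|1-\frac w\zeta\Big|\,d\mu(w)
=\int_0^1\!\!\int_0^1\tr f_t(s[V]_t)\,dt\,dm(s)\,.
$$

Fix $s$ and put $W=\zeta I-sV$. Then
$$
\tr f_t(s[V]_t)=\log|\det(2[W]_t)|-N\log|2[\zeta]_t|\,.
$$
By Lemma~\ref{det} and~\eqref{averages},
$$
\int_0^1\tr f_t(s[V]_t)\,dt\ge\log|\det W|-N\log|\zeta|
=\sum_{j=1}^N\log\Big|1-\frac{s\lambda_j}\zeta\Big|\,.
$$
Integration against $m$ gives~\eqref{pot}. If $|\zeta|>\|V\|$, then $(Wx,x)\ne0$
for all $x\ne0$ and all $s$, so equality holds throughout.
\end{proof}

\begin{lemma}
\label{jensen}
Let $U\not\equiv-\infty$ be subharmonic in $\C$ and $p$-homogeneous. Then $U$ is
integrable with respect to $\mu$, and
$$
p(p+1)\int U\,d\mu\ge\sum_{j=1}^NU(\lambda_j)\,.
$$
\end{lemma}

\begin{proof}
By homogeneity $U(0)$ is $0$ or $-\infty$. Upper semicontinuity along a ray on
which $U$ is finite shows that $U(0)=0$. The Riesz measure
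$\sigma=\frac1{2\pi}\Delta U$ satisfies $\sigma(\{|\zeta|<r\})=cr^p$, again by
homogeneity. So $\sigma$ has no atom at the origin, and $|\zeta|^{-\ve}$ is locally
$\sigma$-integrable for $\ve<p$. The same is then true of $\log|\zeta|$. Fix
$R>\|V\|$. The Riesz decomposition in the disc $|w|<R$ can now be written as
$$
U(w)=\int_{|\zeta|<R}\log\Big|1-\frac w\zeta\Big|\,d\sigma(\zeta)+h(w)\,,
$$
where $h$ is harmonic and $h(0)=0$.

Apply~\eqref{abs} with $\ve<\min(1,p)$. It shows that the first term is integrable
with respect to $\mu$ and $\mu_0$, and that the order of integration may be
changed. By~\eqref{pot}, its integral against $\mu$ is at least its integral
against $\mu_0$.

For $|\zeta|>\|V\|$ we expand the logarithm in the equality case of~\eqref{pot}:
$$
\re\sum_{k\ge1}\frac1{k\zeta^k}\Big(\int w^k\,d\mu-\int w^k\,d\mu_0\Big)=0\,.
$$
Hence $\int w^k\,d\mu=\int w^k\,d\mu_0$ for all $k\ge1$. Since
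$h(w)=\re\sum_{k\ge1}h_kw^k$, we get $\int h\,d\mu=\int h\,d\mu_0$. Both series may
be integrated term by term, because their partial sums are $O(|w|)$ uniformly in
$|w|\le\|V\|$.

Thus $\int U\,d\mu\ge\int U\,d\mu_0$. The last integral equals
$\sum_jU(\lambda_j)\int_0^1s^p\,dm(s)$, and $\int_0^1s^p\,dm=\frac1{p(p+1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Inequality~\eqref{trace} is trivial if $\Bel\equiv-\infty$. Otherwise, by
Theorem~A, Lemma~\ref{jensen} applies to $U=\Bel$, and $\Bel\le\Psi$. We
use~\eqref{marginals} with $f(x)=|x|^p$ and then the positivity of $\mu$:
$$
\int\tr|[V]_t|^p\,d\kappa(t)=p(p+1)\int\Psi\,d\mu
\ge p(p+1)\int\Bel\,d\mu\ge\sum_{j=1}^N\Bel(\lambda_j)\,.
$$
Together with Lemmas~\ref{DB} and~\ref{MD} this gives
$\Bel\le\Mat\le\Dis\le\Bel$.
\end{proof}

\section{Sharp constants from the function $\Bel$}

We first remove the periodicity.

\begin{theorem}
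\label{transfer}
For $0<p<\infty$ and any $\kappa$ the following statements are equivalent.
\begin{itemize}
\item[(a)] $\int\sum_{n\in\Z}|F(n+t)|^p\,d\kappa(t)\ge0$ for all $F\in PW^p$.
\item[(b)] $\int_\R\Psi(g(x))\,dx\ge0$ for all $g\in H^p$.
\item[(c)] $\Bel(0)=0$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix a real Schwartz function $\chi$ with spectrum in $[-1,1]$ and $\chi(0)=1$.

(a)$\Rightarrow$(b). By density we may assume that $g$ is a Schwartz function with
compact spectrum in $(0,\infty)$. For small $\ve$ the function
$F(x)=\re(e^{-i\pi x}g(\ve x))$ extends to an element of $PW^p$. As $\ve\to0$,
$$
\ve\sum_n|F(n+t)|^p=\ve\sum_n\big|[g(\ve n+\ve t)]_t\big|^p
\longrightarrow\int_\R|[g]_t|^p
$$
uniformly in $t\in[0,1]$. It remains to integrate against $\kappa$.

(b)$\Rightarrow$(c). Let $G$ be a polynomial with $G(0)=0$. For $\ve<1$ the
function $g(x)=\chi(\ve x)G(e^{ix})$ belongs to $H^p$. Since $\Psi$ is even and
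$p$-homogeneous,
$$
0\le\ve\int_\R\Psi(g)=\ve\int_\R|\chi(\ve x)|^p\,\Psi(G(e^{ix}))\,dx
\longrightarrow\av{\Psi(G)}\int_\R|\chi|^p\,.
$$

(c)$\Rightarrow$(a). By Theorem~\ref{main}, $\Dis(0)=0$. Suppose first that $F$ is
a real Schwartz function with compact spectrum in $(-\pi,\pi)$. For even $N$,
Poisson's formula shows that $F_N(x)=\sum_jF(x+jN)$ belongs to $\Pol_N(0)$.
Therefore
$$
\int\sum_{-N/2\le n<N/2}|F_N(n+t)|^p\,d\kappa(t)\ge0\,.
$$
The maximum of $|F_N-F|$ on $[-N/2,N/2]$ decreases faster than any power of $N$,
and in the limit we get (a) for $F$. For a complex $F$ of the same kind, apply this
to the real functions $[F(x)]_\tau$ and integrate in $\tau$
using~\eqref{averages}.

Finally, any $F\in PW^p$ is the limit in $L^p$, as $\ve\to0$, of the Schwartz
functions $F((1-\ve)x)\chi(\ve x)$. Their spectra are compact subsets of
$(-\pi,\pi)$. Estimate~\eqref{rough} lets us pass to the limit in (a).
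\end{proof}

\begin{proof}[Proof of Theorem~\ref{norm}]
Take $\kappa=C^p\delta_0-\delta_t$. By~\eqref{samples}, statement (a) means that
$\|T_t\|\le C$. The elements of $H^p$ are the functions $g=f+iHf$ with real
$f\in L^p$, and $[g]_t=\cos\pi t\cdot f+\sin\pi t\cdot Hf$. So (b) means that
$\cos\pi t\cdot I+\sin\pi t\cdot H$ has norm at most $C$ on real functions. This
operator preserves real functions, so by~\eqref{averages} it has the same norm on
complex ones. For $t=\frac12$ the norm is $\cot\frac\pi{2p^*}$ by~\cite{Pi}.
\end{proof}

In the most important cases the Bellman function is explicit. Like the function
in~\cite{VV}, it coincides with the obstacle in one pair of sectors and solves the
Bellman equation, here Laplace's, in the other pair. The harmonic piece is the one
used by Pichorides~\cite{Pi}, Ess\'en~\cite{Es} and Verbitsky~\cite{Ve}. We include
the short computation.

\begin{lemma}
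\label{formula}
Let $1<p<\infty$, $\gamma=\frac\pi{2p}$, and
$\kappa=a\delta_0+b\delta_{1/2}+c\,c_p^{-1}dt$, so that
$$
\Psi(x+iy)=a|x|^p+b|y|^p+c\,|x+iy|^p\,.
$$
Put $\psi(\vf)=\Psi(e^{i\vf})$ and $\beta=-\psi'(\gamma)/p$. Assume that
$\psi(\gamma)=0$ and $(2-p)a\ge0\ge(2-p)b$. Then, with $|x|+i|y|=re^{i\vf}$,
$$
\Bel(x+iy)=
\begin{cases}
\beta r^p\cos p\vf\,,&0\le\vf\le\gamma\,,\\
\Psi(x+iy)\,,&\gamma\le\vf\le\frac\pi2\,.
\end{cases}
$$
\end{lemma}

\begin{proof}
Denote the right side by $u$, and put $k(\vf)=\psi(\vf)-\beta\cos p\vf$. Then
$k'(0)=k(\gamma)=k'(\gamma)=0$. By our assumption the function
$$
q=k''+p^2k=p(p-1)\big(a\cos^{p-2}\vf+b\sin^{p-2}\vf\big)+p^2c
$$
is nondecreasing on $(0,\frac\pi2)$. The function
$\omega=k'\cos p\vf+pk\sin p\vf$ vanishes at $0$ and at $\gamma$, and
$\omega'=q\cos p\vf$. Hence there is a point of $(0,\gamma)$ such that $q\le0$ to
the left of it and $q\ge0$ to the right. In particular, $\omega\le0$ on
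$[0,\gamma]$.

Since $(k/\cos p\vf)'=\omega/\cos^2p\vf$, the quotient $k/\cos p\vf$ is
nonincreasing on $[0,\gamma)$. Its limit at $\gamma$ is $0$. So $k\ge0$ there, that
is, $u\le\Psi$. The function $u$ is $C^1$ and has locally integrable second
derivatives. Its Laplacian is $0$ for $\vf<\gamma$ and $r^{p-2}q\ge0$ for
$\vf>\gamma$. Thus $u$ is subharmonic, and $u\le\Bel\le\Psi$.

It remains to consider the sector $|\arg w|<\gamma$. The function
$(\Bel-u)(z^{1/p})$ is subharmonic and $1$-homogeneous in $\re z>0$, hence convex.
At the point $1+i\tan p\vf$ it lies between $0$ and $k(\vf)/\cos p\vf$. So it is
nonnegative on the line $\re z=1$ and tends to $0$ at both ends. Therefore it
vanishes.
\end{proof}

The lemma applies to each of the three functions
\begin{equation}
\label{three}
\tan^p\gamma\,|x|^p-|y|^p\,,\qquad|x|^p-\cos^p\gamma\,|w|^p\,,\qquad
\sin^p\gamma\,|w|^p-|y|^p
\end{equation}
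of $w=x+iy$ if $1<p\le2$, and to their negatives if $p\ge2$. For sharpness we use
the functions $g_\ve(z)=(1-iz)^{-1/p-\ve}\in H^p$. As $\ve\to0$, the mass of
$|g_\ve|^p$ escapes to $\pm\infty$, where the argument is close to $\pm\gamma$.
Hence for $p\ge1$
\begin{equation}
\label{extremal}
\frac{\|\re g_\ve\|_p}{\|g_\ve\|_p}\to\cos\gamma\,,\qquad
\frac{\|\im g_\ve\|_p}{\|g_\ve\|_p}\to\sin\gamma\,.
\end{equation}
Note that $\cos\gamma$ and $\sin\gamma$ are the numbers $\cos\frac\pi{2p^*}$ and
$\sin\frac\pi{2p^*}$, taken in one order or the other.

\begin{theorem}
\label{sampling}
Let $0<p<\infty$. Every $F\in PW^p$ satisfies
$$
\sin^p\frac\pi{2p^*}\int_\R|F|^p\ \le\ c_p\sum_{n\in\Z}|F(n)|^p\ \le\
\cos^p\frac\pi{2p^*}\int_\R|F|^p\,.
$$
Every polynomial $Q$ of degree less than $N$ satisfies
$$
\sin^p\frac\pi{2p^*}\,\av{\,|Q|^p}\ \le\ \frac{c_p}N\sum_{z^N=1}|Q(z)|^p\ \le\
\cos^p\frac\pi{2p^*}\,\av{\,|Q|^p}\,.
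$$
All constants are sharp, in the second line among those independent of $N$.
\end{theorem}

\begin{proof}
Consider the measures $\kappa=\pm(c_p\delta_0-A\,dt)$, for which
$\Psi(w)=\pm c_p(|\re w|^p-A|w|^p)$. Take $A=\sin^p\frac\pi{2p^*}$ with the plus
sign and $A=\cos^p\frac\pi{2p^*}$ with the minus sign. In both cases $\Bel(0)=0$.
For $p\le1$ this is clear, since $\Psi\ge0$. For $p>1$ it follows from
Lemma~\ref{formula} for the last two functions in~\eqref{three}. Indeed, the
substitution $G\mapsto iG$ shows that interchanging $x$ and $y$ in $\Psi$ does not
change $\Bel(0)$. The first line is now statement (a) of Theorem~\ref{transfer}.

Given $Q$, put $F(x)=e^{-i\pi(N-1)x/N}Q(e^{2\pi ix/N})$. The real functions
$[F(x)]_\tau$ belong to $\Pol_{2N}(0)$. We apply the equality $\Dis(0)=0$ to them
and integrate in $\tau$. This gives the second line.

Suppose one of the four inequalities holds with some other constant $A$. Then
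$\Bel(0)=0$ for the corresponding $\kappa$. For the first line this is
Theorem~\ref{transfer}. For the second it follows from $\Dis=\Bel$, because
$\deg P<N$ in~\eqref{periodic} when $\lambda=0$. So statement (b) holds with this
$A$. For $p\ge1$ we test it on $g_\ve$ and $ig_\ve$ and use~\eqref{extremal}. For
$p<1$ we test it on $g$ and $ig$, where $g(z)=\prod_{j=1}^k(z-j)^{-1}$ and $kp>1$.
This function belongs to $H^p$ and is real on $\R$. In every case $A$ is no better
than the stated constant.
\end{proof}

\begin{theorem}
\label{matsaev}
Let $1<p<\infty$. Every square matrix $V$ with real spectrum satisfies
$$
\|\im V\|_p\le\cot\frac\pi{2p^*}\,\|\re V\|_p\,.
$$
Every square matrix $X=(X_{jk})$ satisfies
$$
\big\|\big(\sign(j-k)X_{jk}\big)\big\|_p\le\cot\frac\pi{2p^*}\,\|X\|_p\,.
$$
In both inequalities this is the best constant independent of the size.
\end{theorem}

\begin{proof}
For $p\le2$ take the first function in~\eqref{three}. Here $\psi$ decreases on
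$[0,\frac\pi2]$, so $\beta\ge0$ and $\Bel\ge0$ on the real axis.
Apply~\eqref{trace} to $V$. For $p>2$ take the negative of this function. Then
$\Bel=\Psi\ge0$ on the imaginary axis, and we apply~\eqref{trace} to $iV$.

Put $\tilde X=(-i\sign(j-k)X_{jk})$. If $X$ is Hermitian, then so is $\tilde X$,
and $X+i\tilde X$ is triangular with real diagonal. So the first inequality implies
the second. For a general $X$, replace each entry $X_{jk}$ by the block
$\left(\begin{smallmatrix}0&X_{jk}\\ \overline{X_{kj}}&0\end{smallmatrix}\right)$,
and do the same with $\tilde X$. We get Hermitian matrices $Z$ and $\tilde Z$ with
$\|Z\|_p^p=2\|X\|_p^p$ and $\|\tilde Z\|_p^p=2\|\tilde X\|_p^p$. The matrix
$Z+i\tilde Z$ is block triangular with Hermitian diagonal blocks, so its spectrum
is real, and the first inequality applies again.

Finally, let $C<\cot\frac\pi{2p^*}$ and $\kappa=C^p\delta_0-\delta_{1/2}$.
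Statement (b) fails by~\eqref{extremal}, so $\Mat(0)=\Bel(0)=-\infty$. Hence some
nilpotent $V$ has $\|\im V\|_p>C\|\re V\|_p$. In a suitable orthonormal basis $V$
is strictly lower triangular, and then $\im V=\tilde X$ for $X=\re V$.
\end{proof}

\noindent{\bf Remark.} Homogeneity is essential to the argument. The measure $\mu$
reproduces the spectra of the matrices $[V]_t$ only after the averaging over
dilations in~\eqref{marginals}. For powers this averaging is a constant factor.
For other functions it is not, and we make no claim about the sharp weak-type
constants of $\RT$.

\end{document}
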